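\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\bbZ}{\mathbf{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ib}{\overline{I}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{Step #1.}\quad}

\title{\large\textbf{THE SHARP INTEGRABILITY THRESHOLD FOR ENTROPY UNDER ORBIT EQUIVALENCE}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ and $H$ be amenable groups, both infinite and finitely generated. Austin proved that Kolmogorov--Sinai entropy scales by the compression constant under a bounded or integrable stable orbit equivalence between their actions. This paper determines how much integrability that formula needs. The threshold is the function $I_G(\log|B_H(r)|)$, where $I_G$ is the isoperimetric profile of $G$ and $B_H(r)$ is a ball in $H$. If just the cocycle from $G$ to $H$ has this moment, then the formula holds. Below the threshold, any orbit equivalence can be modified to absorb an arbitrary Bernoulli shift. When $G=H$, the threshold is the same whether one cocycle or both are restricted.

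For example, the threshold is $(\log r)^{1/d}$ for $\bbZ^d$, and is at most $\log r$ for groups of exponential growth. Entropy is therefore preserved far below the Shannon condition of Kerr and Li. It also follows that $L^p$ orbit equivalence preserves entropy for every $p>0$ and every pair $G,H$ as above.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $G$ and $H$ are countably infinite amenable groups. The group $G$ has a finite symmetric generating set $\Sigma\not\ni e$, and $H$ is also finitely generated unless we say otherwise. We write $|\cdot|_H$ for word length, $B_H(r)$ for the closed ball of radius $r$, and
\[\Lambda_H(r):=\log|B_H(r)|,\]
and likewise for $G$. A \textbf{$G$-system} $(X,\mu,T)$ is a free ergodic measure-preserving action on a standard probability space. Its orbit relation is $\R_T$.

A \textbf{stable orbit equivalence} (\textbf{SOE}) from $(X,\mu,T)$ to an $H$-system $(Y,\nu,S)$ is a measurable bijection $\Phi:U\to V$, between sets of positive measure, which identifies the normalized measures and the restricted orbit relations. It is an \textbf{orbit equivalence} (\textbf{OE}) if $U$ and $V$ are conull. Its partial cocycles $(\alpha,U)$ and $(\beta,V)$ are given by
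\[\Phi(T^gx)=S^{\alpha(g,x)}\Phi(x),\qquad \Phi^{-1}(S^hy)=T^{\beta(h,y)}\Phi^{-1}(y)\]
for $x,T^gx\in U$ and $y,S^hy\in V$. We call $\alpha$ the \textbf{forward cocycle}. Our subject is the formula
\begin{equation}\label{eq:formula}
\mu(U)^{-1}\rmh(\mu,T)=\nu(V)^{-1}\rmh(\nu,S).
\end{equation}

Some hypothesis is needed, because all of these systems are orbit equivalent~\cite{CFW,OW}. Austin~\cite[Theorem A]{Aus} proved~\eqref{eq:formula} in two cases. In the first, called SOE$_\infty$, one has $|\alpha(g,x)|_H\le C|g|_G$ and the same for $\beta$. In the second, called SSOE$_1$, both $\alpha$ and $\beta$ extend to integrable cocycles.

For orbit equivalences, Kerr and Li weakened integrability to the \textbf{Shannon condition}: all the maps $\alpha(g,\cdot)$ and $\beta(h,\cdot)$ have finite Shannon entropy. They proved that it preserves entropy when neither group is locally finite or virtually cyclic~\cite{KL1}, and when both are finitely generated and virtually Abelian~\cite{KL2}. In terms of word length, the Shannon condition on $\alpha$ is guaranteed by integrability of $\Lambda_H(|\alpha(g,\cdot)|_H)$. For groups of exponential growth this is still a first moment. In the other direction, Correia~\cite{Cor1} showed that orbit equivalences between $\bbZ$-systems can change entropy while having almost $\log$-integrable cocycles.

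\subsection{The integrability threshold for entropy}

For a finite set $F\subseteq G$, let $\partial F:=\{(g,s)\in F\times\Sigma:\ sg\notin F\}$. The \textbf{isoperimetric profile} of $G$ is
\[I_G(v):=\max\{|F|/|\partial F|:\ 1\le |F|\le v\},\]
with $I_G(v):=0$ for $v<1$. Define
\[\Theta_{G,H}:=I_G\circ\Lambda_H.\]

Let $\phi:[0,\infty)\to[0,\infty)$ be non-decreasing. A cocycle $\sigma:G\times X\to H$ is \textbf{$\phi$-integrable} if $\int\phi(|\sigma(s,x)|_H)\,d\mu<\infty$ for all $s\in\Sigma$ (compare~\cite{DKLT}). We extend this notion to partial cocycles as follows. Regard each orbit as a graph with edges $(x,T^sx)$, $s\in\Sigma$. For a non-negative function $u$ on edges, put
\[\|u\|:=\sum_{s\in\Sigma}\int u(x,T^sx)\,d\mu(x).\]
A \textbf{weight} is a symmetric measurable function $w$ on edges with values in $[1,\infty)$, and $d_w$ is the path metric that it defines on each orbit. We say that $(\alpha,U)$ is \textbf{$\phi$-controlled} if some weight $w$ satisfies
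\[\|\phi\circ w\|<\infty\qquad\text{and}\qquad|\alpha(g,x)|_H\le d_w(x,T^gx)\quad\text{whenever }x,T^gx\in U.\]
If $\alpha$ extends to a $\phi$-integrable cocycle $\sigma$, then we may take $w=\max(1,|\sigma(s,x)|_H)$. For an SOE$_\infty$ we may take $w$ constant. Since $\Theta_{G,H}(r)=O(r)$, the next theorem contains both cases of Austin's.

\begin{mthm}\label{thm:A}
If the forward cocycle of an SOE is $\Theta_{G,H}$-controlled, then~\eqref{eq:formula} holds. No condition on $\beta$ is needed.
\end{mthm}

\begin{mcor}\label{cor:B}
Let $p>0$. If $\alpha$ and $\beta$ are both $\phi$-controlled for $\phi(r)=r^p$, then~\eqref{eq:formula} holds. In particular, $L^p$ orbit equivalence preserves entropy.
\end{mcor}

The function $\Theta_{G,H}$ cannot be improved, even along a subsequence. Call $\phi$ a \textbf{gauge} if it is non-decreasing and subadditive. This includes all non-decreasing concave functions.

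\begin{mthm}\label{thm:C}
Let $\phi$ be a gauge such that
\begin{equation}\label{eq:below}
\liminf_{r\to\infty}\frac{\phi(r)}{\Theta_{G,H}(r)}=0.
\end{equation}
Suppose that there is an OE from a $G$-system $T$ to an $H$-system $S$ with $\phi$-integrable forward cocycle. Then for every Bernoulli shift $B$ over $H$ there is such an OE from $T$ to $S\times B$. If $G=H$ and $T=S$, then both of its cocycles may be taken $\phi$-integrable.
\end{mthm}

Thus, provided that there is at least one OE with $\phi$-integrable forward cocycle between a $G$-system and an $H$-system of finite entropy, all such OEs preserve entropy if and only if $\Theta_{G,H}=O(\phi)$. For a single group that proviso is automatic, and we obtain a dichotomy.

\begin{mcor}\label{cor:D}
Let $\phi$ be a gauge, and consider OEs between $G$-systems for which both cocycles are $\phi$-integrable.
\begin{enumerate}
\item If $\Theta_{G,G}(r)=O(\phi(r))$ as $r\to\infty$, then they preserve entropy, and two Bernoulli shifts are related by one only if they are isomorphic.
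\item Otherwise, any two non-trivial Bernoulli shifts are related by one.
\end{enumerate}
\end{mcor}

Known isoperimetric profiles~\cite{CS,Pit,Ers} give the following values, up to constant factors.
\begin{center}
\begin{tabular}{l|c|c}
$G=H$ & Shannon moment $\Lambda_G$ & threshold $\Theta_{G,G}$\\ \hline
polynomial growth, degree $d$ & $\log r$ & $(\log r)^{1/d}$\\
polycyclic, exponential growth & $r$ & $\log r$\\
$(\bbZ/2\bbZ)\wr\bbZ^d$ & $r$ & $(\log r)^{1/d}$\\
$\bbZ\wr\bbZ$ & $r$ & $\log r/\log\log r$
\end{tabular}
\end{center}

\begin{rmk}
Austin leaves open whether~\eqref{eq:formula} holds when each $\alpha(g,\cdot)$ and $\beta(h,\cdot)$ is merely integrable over its own domain. It does not. Take an OE between systems of different entropies. Deleting countably many sets of total measure less than $1/2$ makes each of these functions bounded, and the restricted SOE has $\mu(U)=\nu(V)$. This is why our definition compares $\alpha$ with a path metric.
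\end{rmk}

\subsection{Derandomization below the Shannon condition}

Following the strategy of~\cite{Aus}, we prove Theorem~\ref{thm:A} by restricting $\Phi$ until its cocycles generate factors of small entropy. Word length on $H$ plays no special role in this. On any countable group, call a function $\ell$ an \textbf{admissible length} if it is symmetric and subadditive, vanishes at $e$, is at least $1$ elsewhere, and satisfies
\[\sum_h \mathrm{e}^{-\ell(h)}<\infty\qquad\text{and}\qquad \frac{|\{\ell\le t\}|}{t}\to\infty\quad\text{as }t\to\infty.\]
For $A\subseteq U$, the factor \textbf{generated} by $(\alpha,A)$ is the smallest one that contains all the sets $\{x\in A\cap T^{g^{-1}}A:\ \alpha(g,x)=h\}$.

\begin{mthm}[Derandomization]\label{thm:E}
Allow $H$ to be infinitely generated, and let $\ell$ be an admissible length on it. Suppose that some weight $w$ satisfies $\|I_G\circ w\|<\infty$ and
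\[\ell(\alpha(g,x))\le d_w(x,T^gx)\quad\text{whenever }x,T^gx\in U.\]
Then for every $\eps>0$ there is a set $A\subseteq U$ of positive measure such that the factor of $T$ generated by $(\alpha,A)$ and the factor of $S$ generated by $(\beta,\Phi(A))$ both have entropy less than $\eps$.
\end{mthm}

This also gives a statement that can be compared directly with the Shannon condition.

\begin{mcor}\label{cor:F}
Allow $H$ to be infinitely generated. Suppose that $\alpha$ extends to a cocycle $\sigma$, and let $\iota_s(x):=-\log\mu\{x':\ \sigma(s,x')=\sigma(s,x)\}$. If $\int I_G(\iota_s)\,d\mu<\infty$ for all $s\in\Sigma$, then~\eqref{eq:formula} holds.
\end{mcor}

The Shannon condition asks for integrability of $\iota_s$ itself. Corollary~\ref{cor:F} needs only $\sqrt{\iota_s}$ whenever $G$ is not virtually cyclic, and only $\log(1+\iota_s)$ when $G$ has exponential growth.

Section~\ref{sec:formula} deduces the entropy formulae from Theorem~\ref{thm:E}. Section~\ref{sec:finite} uses isoperimetry to build a connected graphing of finite $d_w$-cost, even though $w$ need not be integrable. Section~\ref{sec:small} passes from finite cost to small cost and proves Theorem~\ref{thm:E}. Sections~\ref{sec:tiles} and~\ref{sec:flex} prove Theorem~\ref{thm:C}.

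Several tools are adapted from earlier work. Bounding entropy by a length-weighted cost is Austin's idea, and isoperimetric profiles were brought into quantitative orbit equivalence in~\cite{DKLT}. Section~\ref{sec:finite} uses the moat-packing method for Steiner trees~\cite{GW} and a standard discretization of quasi-concave functions~\cite{BK}. The zero-speed step in Section~\ref{sec:small} is related to the vanishing of cocycle entropy in~\cite{KL2}. Section~\ref{sec:tiles} uses random priorities~\cite{Bro} and region growing~\cite{LR}. Changing a system by permuting blocks of its orbits is classical (see~\cite{FF,KR,Cor1}), as is the use of Baire category on spaces of joinings~\cite{BR,KR}.

\section{Background}

\subsection{Finite subrelations}

A \textbf{finite relation} on $A\subseteq X$ is a measurable equivalence relation on $A$ which is contained in $\R_T$ and has finite classes. The integral of a function over $A$ equals the integral, over a transversal, of its sums over classes. We refer to this as \textbf{averaging over classes}. Choices among finitely many options inside finite classes are always made measurably.

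By~\cite{CFW}, $\R_T$ is an increasing union of finite relations, up to a null set. A Borel graph of bounded degree has a finite Borel proper colouring and a Borel maximal independent set. An aperiodic measure-preserving transformation has sets of arbitrarily small measure that meet almost every orbit. See~\cite{KM} for these facts.

\subsection{Isoperimetry}

The Coulhon--Saloff-Coste inequality~\cite{CS} states that
\begin{equation}\label{eq:CS}
I_G(v)\le C\min\{r:\ |B_G(r)|\ge 2v\}.
\end{equation}
If $G$ is not virtually cyclic, then its growth is at least quadratic~\cite[Corollary 3.5]{Man}, and so $I_G(v)=O(\sqrt v)$. If $G$ is virtually cyclic, then $I_G(v)$ is comparable to $v$.

It is convenient to regularize the profile. For $v>0$, let
\[\Ib(v):=\sup_{0<|F|<\infty}\frac{\min(|F|,v)}{|\partial F|},\qquad J(v):=\frac{v}{\Ib(v)}.\]
Both functions are non-decreasing. Hence both are continuous, $\Ib$ is subadditive, and $\Ib(cv)\le c\Ib(v)$ for $c\ge1$. Amenability says that $\Ib$ is unbounded.

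The next lemma is a recent result of Mukherjee (see~\cite[Theorem 1.5]{Cor2} and the preceding discussion). We include a proof for completeness.

\begin{lem}\label{lem:profile}
There is a constant $C$ such that $I_G\le\Ib\le CI_G$ on $[1,\infty)$.
\end{lem}

\begin{proof}
We must bound $v/|\partial F|$ by $CI_G(v)$ when $|F|>v\ge 1$. Let $\eps:=|\partial F|/|F|$ and $k:=\lceil 98|F|/v\rceil\le 99|F|/v$. If $k\eps>1$, then $v/|\partial F|<99=99|\Sigma|I_G(1)$. So assume that $k\eps\le1$.

The function $\delta(g):=|gF\setminus F|/|F|$ is symmetric and subadditive, is at most $\eps$ on $\Sigma$, and satisfies $\sum_g(1-\delta(g))=|F|$. Put $D_t:=\{\delta\le t\}$, so that $|D_{1/2}|\le2|F|$. If $\eps\le t\le1/2$, then $D_t$ is a finite symmetric generating set. Let $m:=\lfloor 1/(2t)\rfloor\ge1/(4t)$. Translates of $D_t$ by elements of $D_t$-word length $0,3,6,\dots$ are disjoint, so $m|D_t|/3\le|D_t^m|\le|D_{1/2}|$. Thus $|D_t|\le24t|F|$. It follows that $|D_{\min(t,1/2)}|\le24(t+\eps)|F|$ for every $t\ge0$, and hence
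\[\sum_g(1-\delta(g))^k\le\int_0^\infty k\mathrm{e}^{-kt}|D_{\min(t,1/2)}|\,dt+2^{1-k}|F|\le\frac{49|F|}{k}\le\frac v2.\]

Choose $a=(a_1,\dots,a_k)$ uniformly from the Cartesian power $F^k$, and let $E_a:=\{g:\ ga_i\in F\text{ for all }i\}$. The sum above is the expectation of $|E_a|$, so $|E_a|\le v$ with probability at least $1/2$. The sets $E_aa$ partition $F^k$. Therefore the expectation of $|\partial E_a|/|E_a|$ is $\sum_s\mathbf P(sa\notin F^k)\le k\eps$. So some $a$ has $|E_a|\le v$ and $|\partial E_a|/|E_a|\le2k\eps\le198|\partial F|/v$.
\end{proof}

\subsection{Admissible lengths}

\begin{lem}\label{lem:length}
\begin{enumerate}
\item If $H$ is finitely generated, then $\ell_H(h):=2\Lambda_H(|h|_H)$ is admissible.
\item For any countably infinite $H$ and any probability vector $p_0$ on $H$, there is an admissible length with $\ell\le 1+\log4-\log p_0$.
\end{enumerate}
\end{lem}

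\begin{proof}
(1) The function $\Lambda_H$ is subadditive on integers, so $\ell_H$ is subadditive. If $H$ is listed in order of word length, then its $i^{\rm th}$ element has $\mathrm{e}^{-\ell_H}\le i^{-2}$. The set $\{\ell_H\le t\}$ is the largest ball of size at most $\mathrm{e}^{t/2}$, so its size is at least $\mathrm{e}^{t/2}/|B_H(1)|$.

(2) List $H$ as $h_1,h_2,\dots$. Let $p$ be the average of $p_0$, the vector $h_i\mapsto 6/(\pi i)^2$, and their images under inversion. Let $\ell(h)$ be the infimum of $\sum_j(1-\log p(k_j))$ over all factorizations $h=k_1\cdots k_n$ with $n\ge0$. Then $\sum_h\mathrm{e}^{-\ell(h)}\le\sum_{n\ge0}\mathrm{e}^{-n}$ and $\ell(h_i)\le C+2\log i$. The other properties are immediate.
\end{proof}

\section{Proof of the entropy formulae using derandomization}\label{sec:formula}

We need the following combination of~\cite[Lemma 3.1 and Proposition 6.1]{Aus}, which rests on a theorem of Rudolph and Weiss~\cite{RW}. Finite generation is not used in the proofs of those two results.

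\begin{prop}\label{prop:rel}
Let $\Phi:A\to A^*$ be an SOE from $(X,\mu,T)$ to $(Y,\nu,S)$. Let $\pi:X\to X'$ be a factor map with respect to which $(\alpha,A)$ is measurable. Then there are a factor map $\xi:Y\to Y'$ and an SOE $\Phi'$ between the factor actions such that $A$ and $A^*$ are the preimages of the domain and image of $\Phi'$, and $\Phi'\pi=\xi\Phi$ on $A$. If both factor actions are free, then
\[\mu(A)^{-1}\rmh(\mu,T\,|\,\pi)=\nu(A^*)^{-1}\rmh(\nu,S\,|\,\xi).\]
\end{prop}

Here freeness of $X'$ implies freeness of $Y'$. Indeed, suppose that $y=\Phi(x)$ and $\xi(S^hy)=\xi(y)$. Then $S^hy\in A^*$, and $g:=\beta(h,y)$ satisfies $\pi(T^gx)=\pi(x)$. Almost surely this forces $g=e$, and so $h=e$. Stabilizers are therefore trivial on the image of $\Phi'$, which meets almost every orbit.

\begin{lem}\label{lem:deduce}
The conclusion of Theorem~\ref{thm:E} implies~\eqref{eq:formula}.
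\end{lem}

\begin{proof}
Let $c:=\nu(V)/\mu(U)$. This is unchanged if $\Phi$ is restricted. The conclusion of Theorem~\ref{thm:E} is symmetric in the two systems, so it is enough to prove that $\rmh(\nu,S)\ge c\,\rmh(\mu,T)$. We may assume that $\rmh(\mu,T)>0$. By Sinai's theorem for amenable groups~\cite{OW}, $T$ has a Bernoulli factor with entropy in $(0,\eps)$. Joining it to the factor generated by $(\alpha,A)$ gives a free factor $\pi$ of entropy less than $2\eps$. Proposition~\ref{prop:rel} and the addition formula~\cite{WZ} now give
\[\rmh(\nu,S)\ge\rmh(\nu,S\,|\,\xi)=c\,\rmh(\mu,T\,|\,\pi)\ge c\,(\rmh(\mu,T)-2\eps).\]
Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, given Theorem~\ref{thm:E}]
Let $w$ control $\alpha$, and put $w':=2\Lambda_H(\lceil w\rceil)$. This is a weight, and $w'\le4\Lambda_H(w)$. So $\|I_G\circ w'\|<\infty$ by Lemma~\ref{lem:profile}. Subadditivity of $\Lambda_H$ gives $\ell_H(\alpha(g,x))\le d_{w'}(x,T^gx)$. Apply Theorem~\ref{thm:E} and Lemma~\ref{lem:deduce}.
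\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
If $H$ has polynomial growth, then $\Theta_{G,H}(r)\le\Lambda_H(r)=O(\log r)$, and Theorem~\ref{thm:A} applies to $\Phi$. Otherwise Gromov's theorem, in the form proved in~\cite{DW}, gives $|B_H(r)|/r^d\to\infty$ for every $d$. Then $I_H(v)=O(v^p)$ by~\eqref{eq:CS}. So $\Theta_{H,G}(r)=O(r^p)$, and Theorem~\ref{thm:A} applies to $\Phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
Apply Lemma~\ref{lem:length}(2) to the average of the laws of $\sigma(s,\cdot)$, $s\in\Sigma$. The weight $w(x,T^sx):=1+\ell(\sigma(s,x))$ is at most $C+\iota_s(x)$, so $\|I_G\circ w\|<\infty$ by Lemma~\ref{lem:profile}. The cocycle identity gives the other hypothesis of Theorem~\ref{thm:E}.
\end{proof}

\section{Constructing graphings of finite cost}\label{sec:finite}

A \textbf{graphing} on $A\subseteq X$ is a measurable, symmetric and irreflexive subset $\Gamma$ of $\R_T\cap(A\times A)$. It is \textbf{orbit-wise connected} if it generates that relation, up to a null set. If $d$ is a metric on the classes of that relation, then the \textbf{$d$-cost} of $\Gamma$ is
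\[\C_d(\Gamma):=\int_A\ \sum_{y:\,(x,y)\in\Gamma}d(x,y)\,d\mu(x).\]

\begin{prop}\label{prop:finite}
Let $w$ be a weight with $\|I_G\circ w\|<\infty$, and let $\mu(U)>0$. Then some positive-measure subset of $U$ carries an orbit-wise connected graphing of finite $d_w$-cost.
\end{prop}

The idea is that a cluster which is expensive to join to the others must be surrounded by a wide moat. Isoperimetry bounds the perimeter of the moat from below, so there cannot be many such clusters. The next lemma makes this precise.

\begin{lem}[Moats]\label{lem:moat}
Let $u$ be a weight and let $m,r>0$. Let $(\Q_t)_{0<t\le r}$ be a non-decreasing family of finite relations on a set $A$. Suppose that distinct $\Q_t$-classes in one orbit are always at $d_u$-distance at least $t$. Then
\[\int_0^r\int_A\min\Big(1,\frac{m}{|[x]_{\Q_t}|}\Big)\,d\mu(x)\,dt\le2\Ib(m)\|u\|.\]
\end{lem}

\begin{proof}
Let $D(x):=d_u(x,A)$ and fix $t$. For a $\Q_t$-class $C$, let $N(C):=\{x:\ d_u(x,C)<t/2\}$. These sets are finite and pairwise disjoint, and $D=d_u(\cdot,C)$ on $N(C)$. At least $\min(|C|,m)/\Ib(m)$ edges $(x,y)$ lead out of $N(C)$, and each of them satisfies
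\[2D(x)<t\le2D(x)+2u(x,y).\]
Averaging over the classes $N(C)$ bounds the inner integral by
\[\Ib(m)\sum_{s\in\Sigma}\mu\{x:\ 2D(x)<t\le2D(x)+2u(x,T^sx)\}.\]
Now integrate over $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite} when $G$ is not virtually cyclic]
\leavevmode
\step{1}We first choose scales. Both $\Ib$ and $J$ are continuous and unbounded, so there are $1=r_1<m_1<r_2<m_2<\cdots$ with
\[\Ib(m_j)=2\Ib(r_j)\qquad\text{and}\qquad J(r_{j+1})=2J(m_j).\]
Each of the sequences $\Ib(r_j)$ and $J(r_j)$ at least doubles at every step. Hence for $t\ge1$ we have
\begin{equation}\label{eq:scales}
\sum_j\frac{\min(t,r_j)}{J(r_j)}=\sum_{r_j\le t}\Ib(r_j)+\sum_{r_j>t}\frac{t}{J(r_j)}\le4\Ib(t).
\end{equation}
Choose finite relations $\R_j$ which increase to $\R_T$ so quickly that
\[\Ib(r_j)\sum_s\mu\{x:\ (x,T^sx)\notin\R_j\}\le2^{-j}.\]
Let $w_j$ be the weight which equals $\min(w,r_j)$ on edges in $\R_j$ and $r_j$ on all other edges. Write $d_j:=d_{w_j}$. Then
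\begin{equation}\label{eq:short}
d_j(x,y)<r_j\quad\Longrightarrow\quad (x,y)\in\R_j\ \text{ and }\ d_w(x,y)\le d_j(x,y).
\end{equation}
Put $a_j:=\|w_j\|/J(r_j)$. By~\eqref{eq:scales} and Lemma~\ref{lem:profile},
\[\sum_ja_j\le4\|\Ib\circ w\|+1<\infty.\]
Fix $j_0$ such that $4\sum_{j\ge j_0}a_j<\mu(U)$.

\step{2}For $j\ge j_0$ we construct decreasing sets $A_j\subseteq U$, finite relations $\mathcal P_j\subseteq\R_j$ on $A_j$, and increasing graphings $\Gamma_j$ on $U$. Distinct $\mathcal P_j$-classes will be at $d_j$-distance at least $r_j$, and each class will lie in a single component of $\Gamma_j$.

Let $A_{j_0}:=U$, and let $\mathcal P_{j_0}$ be generated by the pairs in $U$ at $d_{j_0}$-distance less than $r_{j_0}$. Let $\Gamma_{j_0}$ consist of a spanning tree of such pairs in each class. By~\eqref{eq:short}, these classes lie in $\R_{j_0}$-classes and $\C_{d_w}(\Gamma_{j_0})\le2r_{j_0}$.

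Given stage $j$, first discard the small classes: let $A_{j+1}$ be the union of the $\mathcal P_j$-classes of size at least $m_j$. Lemma~\ref{lem:moat}, applied to $w_j$ and the constant family $\Q_t=\mathcal P_j$, gives
\begin{equation}\label{eq:discard}
\mu(A_j\setminus A_{j+1})\le\frac{2\Ib(m_j)\|w_j\|}{r_j}=4a_j.
\end{equation}

Next, merge the surviving classes. For $0<t\le r_{j+1}$, let $\Q_t$ be the relation on $A_{j+1}$ generated by $\mathcal P_j$ and the pairs at $d_{j+1}$-distance less than $t$. Put $\mathcal P_{j+1}:=\Q_{r_{j+1}}$. This is contained in $\R_{j+1}$ by~\eqref{eq:short}. Inside each of its classes, run Kruskal's algorithm starting from the $\mathcal P_j$-classes. That is, examine pairs in increasing order of $d_{j+1}$-distance, and add a pair whenever it joins two parts that are not yet joined. Let $\Gamma_{j+1}$ be $\Gamma_j$ together with the added pairs.

All added pairs have $d_{j+1}$-length less than $r_{j+1}$. In a given $\mathcal P_{j+1}$-class, the number having length at least $t$ is one less than the number of $\Q_t$-classes. Every $\Q_t$-class has size at least $m_j$. So~\eqref{eq:short} and Lemma~\ref{lem:moat} give
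\begin{equation}\label{eq:merge}
\C_{d_w}(\Gamma_{j+1}\setminus\Gamma_j)\le2\int_0^{r_{j+1}}\!\!\int_{A_{j+1}}\frac{d\mu(x)\,dt}{|[x]_{\Q_t}|}\le\frac{4\|w_{j+1}\|}{J(m_j)}=8a_{j+1}.
\end{equation}

\step{3}The graphing $\Gamma:=\bigcup_j\Gamma_j$ has finite $d_w$-cost by~\eqref{eq:merge}. The set $A_\infty:=\bigcap_jA_j$ has positive measure by~\eqref{eq:discard}. Let $x,y\in A_\infty$ lie in one orbit, and fix a path of edges between them. For large $j$, this path lies in one $\R_j$-class and has $w$-length less than $r_j$. Then $(x,y)\in\mathcal P_j$, so $\Gamma$ connects $x$ to $y$. The required graphing is the restriction of $\Gamma$ to the union of its components that meet $A_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite} when $G$ is virtually cyclic]
Now $\|w\|<\infty$, so each function $d_w(x,T^gx)$ is integrable. Let $a$ generate an infinite cyclic normal subgroup. Join each point of $U$ to its first return to $U$ under $T^a$. By Kac's formula, this costs at most $2\int d_w(x,T^ax)\,d\mu$.

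For $g\ne e$, let $U_g:=U\cap T^{g^{-1}}U$. Choose $U_g'\subseteq U_g$ which meets almost every $T^a$-orbit that meets $U_g$. Take these sets so small that $\sum_g\int_{U_g'}d_w(x,T^gx)\,d\mu<\infty$, and join each $x\in U_g'$ to $T^gx$. The total cost is finite. For almost every $x\in U_g$, the $T^a$-orbit of $x$ contains some $x'\in U_g'$. By normality, $T^gx'$ lies in the $T^a$-orbit of $T^gx$. Hence $x$ is connected to $T^gx$.
\end{proof}

\section{Proof of the derandomization theorem}\label{sec:small}

Assume the hypotheses of Theorem~\ref{thm:E}. For $x,T^gx\in U$, put
\[d^1(x,T^gx):=\ell_G(g),\qquad d^2(x,T^gx):=\ell(\alpha(g,x)),\qquad d:=d^1+d^2,\]
with $\ell_G$ as in Lemma~\ref{lem:length}. These are metrics, and $d\le Cd_w$.

\begin{prop}\label{prop:small}
For every $\delta>0$, some positive-measure subset of $U$ carries an orbit-wise connected graphing of $d$-cost less than $\delta$.
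\end{prop}

\begin{proof}
\leavevmode
\step{1}Proposition~\ref{prop:finite} gives an orbit-wise connected graphing $\Gamma$ of finite $d$-cost on a set $A_0\subseteq U$. Its degrees are finite almost everywhere. Let finite relations $\R_j$ increase to $\R_T$, and choose increasing forests in $\Gamma\cap\R_j$ with the same components as $\Gamma\cap\R_j$. Replacing $\Gamma$ by their union, we may assume that it is a tree on the trace of $A_0$ in each orbit.

Obtain $A_{k+1}$ from $A_k$ by deleting the leaves of $\Gamma|A_k$. Each tree remains infinite and connected, so $\mu(A_k)>0$ and $\Gamma|A_k$ is orbit-wise connected. If $A_\infty:=\bigcap_kA_k$ is null, then $\C_d(\Gamma|A_k)\to0$ and we are done.

Suppose instead that $\mu(A_\infty)>0$. An intersection of subtrees is connected, so $\Gamma|A_\infty$ is orbit-wise connected. By local finiteness, its degrees are at least $2$. Its average degree is at most $2$, because it is an increasing union of forests with finite components. So it arranges the trace of $A_\infty$ in almost every orbit into a single bi-infinite line.

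\step{2}We show that this line has zero speed. Let $E$ be the set of directed edges $(x_0,x_1)$ of $\Gamma|A_\infty$. Give it the finite measure obtained from $\mu$ by counting the two edges at each vertex. An element of $E$ determines an enumeration $(x_n)_{n\in\bbZ}$ of its line. The shift $R(x_0,x_1):=(x_1,x_2)$ preserves the measure, since it is the composition of reversing an edge and exchanging the two edges at a vertex.

Let $i\in\{1,2\}$. By Kingman's theorem, $d^i(x_0,x_n)/|n|$ converges almost everywhere and in $L^1$, both as $n\to\infty$ and as $n\to-\infty$. The two limits agree, because $d^i(x_0,x_n)$ and $d^i(x_0,x_{-n})$ have the same conditional expectation on the $R$-invariant sets. Let $N_t(x)$ be the number of points of $A_\infty$ within $d^i$-distance $t$ of $x$. Wherever the limit is positive, $N_t(x_0)=O(t)$.

Admissibility rules this out. We give the argument for $i=2$; for $i=1$, use $T$ and $\ell_G$ in place of $S$ and $\ell$. Transfer $N_t$ to $A^*:=\Phi(A_\infty)$, and let $B:=\{\ell\le t/2\}$. For almost every $y\in Y$,
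\[\sum_{b\in B:\ S^by\in A^*}\frac1{N_t(S^by)}\le1,\]
because each denominator is at least the number of terms. Integrating gives $\int_{A^*}t/N_t\,d\nu\le t/|B|$, which tends to $0$. By Fatou's lemma, $\liminf_t t/N_t=0$ almost everywhere.

Therefore $f_n:=d(x_0,x_n)$ satisfies $\int_Ef_n=o(n)$.

\step{3}Fix $n$ with $\int_Ef_n<\delta n/2$. Let $M:=\max_{|j|\le n}d(x_0,x_j)$, which is integrable. For all $k\ge1$,
\[f_k\le\frac1n\sum_{j=0}^{k-1}f_n\circ R^j+M+M\circ R^k.\]
To see this, go from $x_0$ to $x_i$, where $0\le i<n$. Then advance in steps of $n$ until the index is at least $k$, and finally return to $x_k$. Apply the triangle inequality and average over $i$.

Let $A\subseteq A_\infty$ have positive measure, and join consecutive points of $A$ along each line. This graphing is orbit-wise connected. Apply the inequality above with $k$ the return time to $\{x_0\in A\}$. By Kac's formula, the cost is at most
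\[\frac1n\int_Ef_n+2\int_{\{x_0\in A\}}M.\]
This is less than $\delta$ if $\mu(A)$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Take $\Gamma$ and $A$ from Proposition~\ref{prop:small}. For $g\ne e$ and $h\in H$, let
\[A_{g,h}:=\{x:\ (x,T^gx)\in\Gamma,\ \alpha(g,x)=h\},\qquad L_{g,h}:=\ell_G(g)+\ell(h)\ge1.\]
Then $\sum_{g,h}L_{g,h}\,\mu(A_{g,h})<\delta$. The $T$-factor generated by these sets contains their union $A$. It also determines $(\alpha,A)$, since $\alpha$ can be multiplied along paths in $\Gamma$.

For $p\in[0,1]$ and $m\ge0$ we have
\[-p\log p-(1-p)\log(1-p)\le(m+1)p+\mathrm{e}^{-m}.\]
Apply this with $p=\mu(A_{g,h})$ and $m=KL_{g,h}$. By subadditivity, the entropy of our factor is at most
\[(K+1)\delta+\sum_{g\ne e,\,h}\mathrm{e}^{-KL_{g,h}}.\]
The sum is finite for $K=1$ and tends to $0$ as $K\to\infty$.

The sets $\Phi(A_{g,h})$ describe the same labelled graph in terms of $S$. So the $S$-factor that they generate determines $(\beta,\Phi(A))$. Its entropy obeys the same bound with $\delta\nu(V)/\mu(U)$ in place of $\delta$. Choose $K$ large, and then $\delta$ small.
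\end{proof}

\section{Tilings at several scales}\label{sec:tiles}

We turn to Theorem~\ref{thm:C}. Using the given OE, we assume that $G$ and $H$ act on one space $(W,\omega)$ with the same orbits. We write the $G$-action as $z\mapsto gz$. Let $\rho$ be the word metric of $H$ on each orbit, and abbreviate $\Lambda:=\Lambda_H$.

Replacing $\phi$ by $1+\phi$, we assume that $\phi\ge1$. This preserves~\eqref{eq:below}, because $\Theta_{G,H}$ is unbounded. By hypothesis, the function
\[f(z):=\sum_{s\in\Sigma}\phi(\rho(z,sz))\]
is integrable. Subadditivity gives $\phi(r)/r\le2\phi(t)/t$ for $r\ge t>0$. Together with~\eqref{eq:below}, this implies that $\phi(r)/r\to0$.

The threshold arises as follows. A tile of $v$ points carries one of $\mathrm{e}^{O(v)}$ names. So a ball of radius $r$ offers enough room to rearrange tiles by name once $\Lambda(r)$ is a large multiple of $v$. Doing so costs about $\phi(r)$ on each boundary edge, and those edges have density about $1/I_G(v)$. This section constructs the tiles.

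\begin{lem}\label{lem:blocks}
For $v\ge1$ there is a finite relation $\approx$ on $W$ whose classes have size at most $v$ and which satisfies $\sum_s\omega\{z\not\approx sz\}\le2/I_G(v)$.
\end{lem}

\begin{proof}
Let $F$ attain $I_G(v)$. Colour $W$ measurably with finitely many colours so that, for all $z$ and $s\in\Sigma$, the points of $F^{-1}z\cup F^{-1}sz$ have distinct colours. Order the colours uniformly at random. Send $z$ to the point of $F^{-1}z$ with the earliest colour, and let the classes be the fibres of this map. They have size at most $|F|$. The points $z$ and $sz$ are separated with probability
\[\frac{|F^{-1}\triangle F^{-1}s|}{|F^{-1}\cup F^{-1}s|}\le\frac{|F\triangle s^{-1}F|}{|F|}.\]
The right-hand sides sum to $2|\partial F|/|F|$, so some ordering has the required property.
\end{proof}

These classes may have very large $\rho$-diameter. We next cut them into pieces whose size and diameter are compatible, allowing the scale to vary from piece to piece.

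\begin{lem}\label{lem:tiles}
Let $0<\eta<1$ and $\kappa\ge1$. There are a finite relation $\sim$ on $W$, whose classes we call \textbf{tiles}, and a bounded measurable \textbf{scale} function $r:W\to\{0,2,4,8,\dots\}$, constant on tiles, such that:
\begin{enumerate}
\item $\omega\{r=0\}<\eta$;
\item a tile of scale $r>0$ is connected by $\Sigma$-edges, has $\rho$-diameter at most $2r$, and has at most $\Lambda(r)/\kappa$ points;
\item $\displaystyle\sum_s\int_{\{z\not\sim sz\}}\phi(r(z))\,d\omega<\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
\leavevmode
\step{1}Let $\delta:=\eta/20$ and
\[\phi_R(t):=\sup_{r\ge R}\phi(r)\min(1,t/r).\]
Then $\phi_R\le2\phi$, and $\phi_R\to0$ pointwise as $R\to\infty$. By dominated convergence, we may fix $R\ge1$ so that $\zeta(z):=\sum_s\phi_R(\rho(z,sz))$ has integral less than $\delta$. Give each point the mass $m(z):=1+\zeta(z)/\delta$, so $\int m\le2$. For a finite set $C$, write $m(C)$ for the sum of its masses. Increasing $\kappa$ only strengthens the lemma, so assume that $\kappa>\Lambda(R)$.

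Let $n$ be a large power of $2$, and put $v:=\delta\Lambda(n)/\kappa$. By Lemma~\ref{lem:profile}, $I_G(v)\ge c\,\Theta_{G,H}(2n)$ for a constant $c>0$ that does not depend on $n$. So by~\eqref{eq:below} we can choose $n$ with $2\phi(n)/I_G(v)<\delta$.

Apply Lemma~\ref{lem:blocks}, and call its classes blocks. A block $C$ is \textbf{heavy} if $m(C)>|C|/\delta$. Heavy blocks cover measure at most $2\delta$. We make each of them a tile of scale $0$, which gives (1). Every other block has mass at most $\Lambda(n)/\kappa$.

\step{2}From each remaining block we remove pieces in rounds, indexed by $r=n,n/2,n/4,\dots$. Let $B(x,t)$ denote the set of points of the block which have not yet been removed and lie within $\rho$-distance $t$ of $x$. Throughout round $r$, every remaining point $x$ will satisfy
\begin{equation}\label{eq:invariant}
m(B(x,r))\le\Lambda(r)/\kappa.
\end{equation}
This holds for $r=n$. If any point remains, then~\eqref{eq:invariant} forces $\Lambda(r)\ge\kappa$, and so $r>R$.

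In round $r$, repeat the following while some remaining $x$ has $m(B(x,r))\le2m(B(x,r/2))$. Choose $t$ uniformly from $[r/2,r]$. An edge $(y,sy)$ can lead from $B(x,t)$ to a remaining point outside it only if $y\in B(x,r)$, and then it does so with probability at most $\min(1,2\rho(y,sy)/r)$. Hence for some $t$ the number $N$ of such edges satisfies
\begin{equation}\label{eq:charge}
\phi(r)N\le2\sum_{y\in B(x,r)}\zeta(y)\le2\delta\,m(B(x,r))\le4\delta\,m(B(x,t)).
\end{equation}
Remove $B(x,t)$ as a piece of scale $r$.

When the round ends, every remaining $x$ satisfies
\[m(B(x,r/2))<\Lambda(r)/(2\kappa)\le\Lambda(r/2)/\kappa.\]
This is~\eqref{eq:invariant} for the next round. The block is therefore exhausted by rounds with $r>R$.

\step{3}Let the tiles of positive scale be the connected components of the pieces. Passing to components cuts no further edges, and (2) follows from~\eqref{eq:invariant}.

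Edges between different blocks contribute less than $\delta$ to the sum in (3). An edge between two pieces of one block is counted in~\eqref{eq:charge} for the earlier piece, whose scale is at least that of the later one. Counting both orientations and averaging over blocks, these edges contribute at most $8\delta\int m\le16\delta$. This proves (3).
\end{proof}

\section{Changing entropy below the threshold}\label{sec:flex}

We keep the setting of Section~\ref{sec:tiles}. For a standard probability space $K$, let $W_K$ be the space of points of $W$ equipped with an i.i.d.\ $K$-valued labelling of their orbits. Both groups act on it by moving the point and keeping the labelling. As a $G$-system it is $W\times K^G$, and as an $H$-system it is $W\times K^H$. We lift $\rho$, $f$ and tilings from $W$ to $W_K$. For an orbit-preserving map $\Psi$ between two such spaces, put
\[f_\Psi(x):=\sum_{s\in\Sigma}\phi\big(\rho(\Psi x,\Psi(sx))\big).\]

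\begin{prop}\label{prop:flex}
For any $K$ and $L$, there is an OE $\Psi:W_K\to W_L$ such that $f_\Psi$ and $f_{\Psi^{-1}}$ are both integrable.
\end{prop}

\subsection{A space of orbit joinings}

We may assume that $W$, $K$ and $L$ are zero-dimensional compact metrizable spaces and that $G$ acts continuously on $W$. Put $X:=W\times K^G$ and $Y:=W\times L^G$. Let $\mathcal B$ be the Polish group of permutations of $G$ that fix $e$. Then $G$ acts by homeomorphisms on $X\times Y\times\mathcal B$ according to
\[g(x,y,c):=\big(gx,\ c(g)y,\ c(\,\cdot\,g)c(g)^{-1}\big).\]
Let $\mathcal J$ be the set of invariant probability measures that have the given marginals on $X$ and $Y$. It is Polish in the weak topology. For $\lambda\in\mathcal J$, let
\[\M(\lambda):=\sum_s\int\Big(\phi\big(\rho(y,c(s)y)\big)+\phi\big(\rho(x,c^{-1}(s)x)\big)\Big)\,d\lambda,\]
where $c^{-1}$ is the inverse permutation.

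Suppose that $\lambda_k\to\lambda$ in $\mathcal J$. Each event $\{c(s)=g\}$ is clopen, and each event $\{\rho(y,gy)=j\}$ can be approximated by clopen sets under the fixed marginal. Hence the law of $\rho(y,c(s)y)$ converges in total variation, and similarly for $\rho(x,c^{-1}(s)x)$. It follows that $\M$ is lower semicontinuous. It also follows that $\M(\lambda_k)\to\M(\lambda)$ if the integrands are uniformly integrable along the sequence.

We use joinings of the following special kind. Let $M$ be a standard probability space with measure-preserving maps to $K$ and $L$. These induce factor maps $\pi_X$ and $\pi_Y$ from $Z:=W_M$ to $X$ and $Y$. A \textbf{bounded rearrangement} is a measurable bijection $\theta$ of $Z$ which moves points within their orbits, by distances that are bounded in both word metrics. Such a map preserves the measure. Define $c_z\in\mathcal B$ by $\theta(gz)=c_z(g)\theta z$. The map
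\[z\mapsto(\pi_Xz,\ \pi_Y\theta z,\ c_z)\]
is equivariant, so its law $\lambda$ lies in $\mathcal J$. We call such a joining \textbf{elementary}. It satisfies
\[\M(\lambda)=\int f_\theta+\int f_{\theta^{-1}}<\infty.\]
The flip $(x,y,c)\mapsto(y,x,c^{-1})$ sends this joining to the elementary joining of $Y$ and $X$ defined by $\theta^{-1}$, and preserves $\M$. So the next lemma also holds with the roles of $X$ and $Y$ exchanged.

\subsection{Exchanging tiles}

\begin{lem}\label{lem:perturb}
Let $\lambda$ be elementary, and let $B\subseteq Y$ be clopen. Then there are elementary joinings $\lambda_k\to\lambda$ and measurable sets $A_k\subseteq X$ such that
\[\M(\lambda_k)\to\M(\lambda)\qquad\text{and}\qquad\lambda_k\big(\{x\in A_k\}\triangle\{y\in B\}\big)\to0.\]
\end{lem}

\begin{proof}
Let $Z=W_M$ and $\theta$ define $\lambda$. Let $P(x)$ and $Q(y,c)$ be continuous functions with finite ranges, where $Q$ depends on $c$ only through its restriction to a finite set $D\subseteq G$. Fix $0<\eta<1$. We construct an elementary joining under which $(P,Q)$ has nearly the same law as before, but $Q$ is nearly a function of $x$.

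\step{1}Put $q(z):=Q(\pi_Y\theta z,c_z)$. Choose a function $\tilde q$, with values in the range of $Q$, which differs from $q$ on a set of measure less than $\eta$ and depends only on the point of $W$ and finitely many labels. Set
\[a(z):=(P(\pi_Xz),\tilde q(z)).\]
This takes values in a finite set $\mathsf A$. For some finite $D_0\subseteq G$ containing $e$, it depends only on the point of $W$ and the labels on $D_0z$.

Apply Lemma~\ref{lem:tiles} with this $\eta$ and a large $\kappa$, to be specified below. Choose a root in each tile, as a function of the point of $W$. The \textbf{shape} of a tile $\tau$ with root $z_0$ is the set $E\subseteq G$ such that $\tau=Ez_0$. Its \textbf{name} is $a_\tau:=(a(gz_0))_{g\in E}$, and we write $a_\tau=(p_\tau,q_\tau)$ for its two coordinates.

For each positive scale $r$ that occurs, choose a measurable maximal subset of $W$ whose points are at $\rho$-distance more than $2r$ from each other. Form its Voronoi cells, breaking ties measurably. Each cell $C$ has $|C|\ge\mathrm{e}^{\Lambda(r)}$ and $\rho$-diameter at most $4r$. Assign each tile of scale $r$ to the scale-$r$ cell that contains its root.

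\step{2}Let $Z':=W_{M\times K}$, and lift $\theta$, $\pi_X$, $\pi_Y$ and $a$ to it. Let $\pi_X':Z'\to X$ be the factor map which reads the new $K$-labels. Let $p_\tau'$ be the name of $\tau$ for the function $P\circ\pi_X'$.

For the rest of this step, condition on the point of $W$. Then $p_\tau'$ is independent of $a_\tau$ and has the same law as $p_\tau$. For each tile of positive scale, take a random map $u_\tau$ from $P$-names to $Q$-names such that $u_\tau(p)$ has the conditional law of $q_\tau$ given $p_\tau=p$. Take these maps independent of each other and of all labels. Then
\[a_\tau':=(p_\tau',u_\tau(p_\tau'))\]
is an independent copy of $a_\tau$.

Fix a cell $C$ of scale $r$, and put $v:=\Lambda(r)/\kappa\ge1$. Let $N_{E,i,j}$ be the number of tiles assigned to $C$ that have \textbf{type} $(E,i,j)$: shape $E$, $a_\tau=i$ and $a_\tau'=j$. A connected shape with at most $v$ points is the range of a walk from $e$ of at most $2v$ steps. So there are at most $((|\Sigma|+1)|\mathsf A|)^{2v}$ types.

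The difference $N_{E,i,j}-N_{E,j,i}$ is a sum of at most $|C|$ terms, one for each tile. Each term has mean zero and absolute value at most $1$. The terms for $\tau$ and $\tau'$ are independent unless $D_0\tau$ meets $D_0\tau'$, and for a given $\tau$ this happens for at most $|D_0|^2v$ tiles $\tau'$. Bounding the variance, we obtain
\begin{align}
\mathbf E\Big[v\sum_{E,i,j}|N_{E,i,j}-N_{E,j,i}|\Big]&\le v\,((|\Sigma|+1)|\mathsf A|)^{2v}\,|D_0|\sqrt{v|C|}\nonumber\\
&\le\mathrm{e}^{C_1v-\Lambda(r)/2}|C|\ \le\ r^{-1/4}|C|.\label{eq:unpaired}
\end{align}
Here $C_1$ depends only on $\Sigma$, $\mathsf A$ and $D_0$. The last inequality holds when $\kappa\ge4C_1$, because $\mathrm{e}^{\Lambda(r)}\ge r$.

In each cell there are only finitely many possibilities for the maps $u_\tau$. Fix one for which the expectation over the labels alone is at most $r^{-1/4}|C|$, choosing it measurably as a function of the centre of the cell in $W$. The names $u_\tau(p_\tau')$ then define a measurable function $q'$ on $X$ such that $a_\tau'$ is the name of $\tau$ for
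\[a'(z):=\big(P(\pi_X'z),\,q'(\pi_X'z)\big).\]
On tiles of scale $0$, let $q'$ be constant.

\step{3}Within each cell, pair as many tiles of type $(E,i,j)$ as possible with tiles of type $(E,j,i)$. If $i=j$, pair each tile with itself. By~\eqref{eq:unpaired} and averaging over cells, the unpaired tiles of scale $r>0$ cover measure at most $r^{-1/4}$ in $Z'$. All positive scales are powers of $2$ with $r\Lambda(1)\ge\Lambda(r)\ge\kappa$. So we may choose $\kappa$ in Step 1 so that these bounds sum to less than $\eta$.

Cancel the pairs in which some corresponding points are further apart in the $G$-metric than a large constant. If that constant is large enough, then this affects measure less than $\eta$. For each remaining pair $Ez_0$, $Ez_1$, let $\sigma$ exchange $gz_0$ and $gz_1$ for all $g\in E$. Let $\sigma$ fix all other points. This is a bounded rearrangement of $Z'$ with three properties:
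\begin{itemize}
\item $\rho(z,\sigma z)\le8r(z)$;
\item $\sigma(gz)=g\sigma z$ whenever $z\sim gz$;
\item $a(\sigma z)=a'(z)$ whenever the tile of $z$ is still paired.
\end{itemize}

Let $\lambda'$ be the elementary joining defined by $Z'$, $\pi_X'$, $\pi_Y$ and $\theta\sigma$, and write $c_z'$ for its permutations. If $Dz$ lies in the tile of $z$, then $c_z'$ agrees with $c_{\sigma z}$ on $D$, and so $Q(\pi_Y\theta\sigma z,c_z')=q(\sigma z)$. Since $\phi\ge1$, Lemma~\ref{lem:tiles}(3) shows that $Dz$ leaves the tile of $z$ with probability at most $\eta\sum_{g\in D}|g|_G$. Therefore
\begin{equation}\label{eq:copy}
\big(P(\pi_X'z),\,Q(\pi_Y\theta\sigma z,c_z')\big)=\big(P(\pi_X\sigma z),\,q(\sigma z)\big)=a'(z)
\end{equation}
outside a set of measure at most $\eta':=\eta\,(4+\sum_{g\in D}|g|_G)$. The other four exceptional sets come from tiles of scale $0$, unpaired tiles, cancelled pairs, and $\{q\circ\sigma\ne\tilde q\circ\sigma\}$.

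Since $\sigma$ preserves the measure, \eqref{eq:copy} shows that the laws of $(P,Q)$ under $\lambda'$ and $\lambda$ are within $\eta'$ in total variation. It also shows that $\lambda'\{Q(y,c)\ne q'(x)\}\le\eta'$.

\step{4}Fix a countable list consisting of the clopen subsets of $X$, the clopen subsets of $Y$, and the sets $\{c(g)=h\}$. Let $P_k$ and $Q_k$ record membership of $B$ and of the first $k$ sets in this list. Carry out the construction for them, with $\eta$ so small that $\eta'<1/k$. This gives $\sigma_k$ and $\lambda_k$. The algebra generated by our list contains a base for the topology, so $\lambda_k\to\lambda$. The functions $q'$ provide the sets $A_k$.

It remains to prove uniform integrability. If $z\sim sz$, then $\rho(\sigma_kz,\sigma_k(sz))=\rho(\sigma_kz,s\sigma_kz)$. Otherwise this distance is at most $\rho(z,sz)+8r(z)+8r(sz)$. By subadditivity of $\phi$ and Lemma~\ref{lem:tiles}(3),
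\[f_{\sigma_k}\le f\circ\sigma_k+f+e_k,\qquad\text{where }e_k\ge0\text{ and }\int e_k\le16/k.\]
The laws of $f$ and $f\circ\sigma_k$ do not depend on $k$, so the functions $f_{\sigma_k}$ are uniformly integrable.

Let $b$ bound the displacement of $\theta$ in both metrics. The points $\theta^{-1}z$ and $\theta^{-1}(sz)$ are joined by a path of at most $2b+1$ edges. So the triangle inequality gives
\[f_{\theta\sigma_k}\le f_{\sigma_k}+2|\Sigma|\phi(b),\qquad f_{\sigma_k\theta^{-1}}(z)\le|\Sigma|\sum_{|g|_G\le2b+1}f_{\sigma_k}(g\theta^{-1}z).\]
Since $\sigma_k\theta^{-1}=(\theta\sigma_k)^{-1}$, the integrands that define $\M(\lambda_k)$ are uniformly integrable. Hence $\M(\lambda_k)\to\M(\lambda)$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Proposition~\ref{prop:flex}]
Let $\mathcal E$ be the set of elementary joinings with $\M<1+2\int f$. It is non-empty, as we see by taking $M=K\times L$ and $\theta=\mathrm{id}$. Its closure $\overline{\mathcal E}$ in $\mathcal J$ is Polish, and $\M$ is finite there by lower semicontinuity.

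For a clopen set $B\subseteq Y$ and $n\ge1$, consider those $\lambda\in\overline{\mathcal E}$ for which some measurable $A\subseteq X$ has
\[\lambda\big(\{x\in A\}\triangle\{y\in B\}\big)<1/n.\]
We may always take $A$ clopen, so this set of joinings is open in $\overline{\mathcal E}$. It is dense by Lemma~\ref{lem:perturb}. The same holds with $X$ and $Y$ exchanged. By Baire's theorem, some $\lambda$ lies in all of these countably many sets.

Under this $\lambda$, each of $x$ and $y$ is almost surely a function of the other. So $y=\Psi x$ for an isomorphism of measure spaces $\Psi:X\to Y$. Invariance of $\lambda$ gives $\Psi(gx)=c(g)\Psi x$ for all $g$, almost surely. Since $c$ is a permutation of $G$, the map $\Psi$ is an OE. Finally, $\int f_\Psi+\int f_{\Psi^{-1}}=\M(\lambda)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply Proposition~\ref{prop:flex} with $K$ a point and $L$ the base of $B$. As a $G$-system $W_K$ is $T$, and as an $H$-system $W_L$ is $S\times B$. Integrability of $f_\Psi$ says exactly that the forward cocycle between these systems is $\phi$-integrable. If $G=H$ and $T=S$, start from the identity OE. Then $\rho$ is the word metric of $G$, and integrability of $f_{\Psi^{-1}}$ gives the same conclusion for the other cocycle.
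\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Bernoulli shifts over $G$ are classified by entropy~\cite{OW}. So (1) follows from Theorem~\ref{thm:A}. By the same classification, of any two non-trivial Bernoulli shifts one is isomorphic to the product of the other with a possibly trivial Bernoulli shift. So (2) follows from Theorem~\ref{thm:C}.
\end{proof}

\begin{rmk}
The function $I_G$ in Corollary~\ref{cor:F} is also optimal for every $G$. Let $\psi$ be a gauge with $\liminf\psi/I_G=0$. Then $\phi(r):=\psi(\Lambda_G(\lceil r\rceil))$ is a gauge. It satisfies~\eqref{eq:below} with $H=G$, by Lemma~\ref{lem:profile} and because $\Lambda_G$ has bounded increments. So Theorem~\ref{thm:C} gives an entropy-changing OE for which $\psi(\ell_G(\alpha(s,\cdot)))$ is integrable. Since
\[\mu\{\iota_s>\ell_G(\alpha(s,\cdot))+t\}\le\mathrm{e}^{-t}\sum_g\mathrm{e}^{-\ell_G(g)},\]
the function $\psi(\iota_s)$ is integrable too.
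\end{rmk}

\section{Further questions}

Our results identify the threshold for a condition on one cocycle, and for a common condition on both cocycles when $G=H$. They do not decide whether two different conditions can help each other.

\begin{ques}
Let $\phi=o(\Theta_{G,H})$ and $\psi=o(\Theta_{H,G})$ be gauges. Suppose that some OE between systems of finite entropy has $\phi$-integrable $\alpha$ and $\psi$-integrable $\beta$. Must there be such an OE that changes entropy?
\end{ques}

\begin{ques}
What replaces the hypothesis of Corollary~\ref{cor:F} when neither group is finitely generated?
\end{ques}

\end{document}
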